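\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem*{definition}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem*{question}{Question}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}

\title[Quadratic Curvature Decay]{On the fundamental group of manifolds with nonnegative Ricci curvature and quadratic curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct a complete manifold with nonnegative Ricci curvature and quadratic curvature decay whose fundamental group is not finitely generated. Thus Milnor's conjecture fails at the critical rate of decay, in every dimension $n\geq 21$. The construction rests on a diffeomorphism of $S^3\times S^3\times S^3$ which shears a free torus action. Its iterates both untwist the covering transformations and collapse the cross sections, with uniform curvature bounds.
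\end{abstract}
\maketitle

\section{\bf{Introduction}}
In \cite{Mi}, Milnor conjectured that a complete manifold with nonnegative Ricci curvature has finitely generated fundamental group. For nonnegative sectional curvature this follows from the soul theorem \cite{CG}. The conjecture also holds under Euclidean volume growth \cite{Li}\cite{An}, under small linear diameter growth \cite{So}, and in dimension three \cite{Liu}. In general it is false \cite{BNS1}.

\begin{theorem}[Bru\`e-Naber-Semola]\label{thmBNS}
Every subgroup of $\mathbb{Q}/\mathbb{Z}$ is the fundamental group of a complete $7$-manifold with nonnegative Ricci curvature.
\end{theorem}

See \cite{BNS2} for dimension six, and also the recent paper of Wu and Yan \cite{WY}. One would like to know how much control of the curvature at infinity restores finite generation.

\begin{definition}
A complete manifold $M$ has quadratic curvature decay if, for some $p\in M$ and $C>0$,
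$$|\Rm|\leq \frac{C}{(1+r)^2},\qquad r=d(p,\cdot).$$
\end{definition}

This rate is the borderline. If $|\Rm|\leq C(1+r)^{-2-\delta}$ with $\delta>0$, then $M$ has finite topological type by the work of Abresch \cite{Ab}; see also \cite{Ka}. For manifolds with $\Ric\geq 0$ and sectional curvature at least $-Cr^{-2}$, Sha and Shen \cite{SS} obtained finite topological type under additional hypotheses on the volume. Jiang and Yang \cite{JY} found examples of infinite topological type with this one-sided bound. In the examples of theorem \ref{thmBNS}, a positively curved factor collapses at infinity, so $r^2|\Rm|$ is unbounded. To our knowledge, the following case of Milnor's problem has remained open.

\begin{question}
Let $M$ be a complete manifold with nonnegative Ricci curvature and quadratic curvature decay. Is $\pi_1(M)$ finitely generated?
\end{question}

We show that the answer is no.

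\begin{theorem}\label{thm1}
There is a complete Riemannian manifold $M^{21}$ with nonnegative Ricci curvature and quadratic curvature decay such that $\pi_1(M)\cong\mathbb{Z}[\frac12]/\mathbb{Z}$.
\end{theorem}

\begin{remark}
The curvature bound is two-sided, and the exponent $2$ cannot be increased. We do not claim that the dimension is the least possible.
\end{remark}

\begin{cor}\label{cor1}
For every $n\geq 21$ there is a complete $n$-manifold with nonnegative Ricci curvature, quadratic curvature decay and infinitely generated fundamental group. For $n\geq 22$ the group can be taken torsion free.
\end{cor}

The volume growth of any such manifold is restricted by the following result \cite{Li}\cite{An}.

\begin{theorem}[Li, Anderson]\label{thmLA}
Let $M^n$ be complete with nonnegative Ricci curvature. If $\Vol(B(p,r))\geq cr^n$ for some $c>0$ and all $r$, then $\pi_1(M)$ is finite.
\end{theorem}

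Even under quadratic curvature decay, the constant $c$ cannot be replaced by a function tending to zero.

\begin{cor}\label{cor2}
Let $\eta(r)$ be any positive function with $\lim_{r\to\infty}\eta(r)=0$. The manifold in theorem \ref{thm1} can be chosen so that $\Vol(B(p,r))\geq \eta(r)r^{21}$ for all large $r$.
\end{cor}

The outline of the construction is that of Bru\`e, Naber and Semola \cite{BNS1}. One alternates two steps. The first doubles the order of the fundamental group. The second untwists the new group action through invariant metrics of positive Ricci curvature on the cross section. For quadratic decay there are two obstacles: the amount of twisting grows with the order of the group, and each doubling costs a definite fraction of the volume of the cross section.

We remove both with a diffeomorphism $\Phi$ of $(S^3)^3$ which conjugates a free $T^2$-action to its composition with a shear. An arbitrarily large twist is then undone by repeating one fixed deformation. The same deformation, after dividing by a circle, gives a path of metrics on a closed $8$-manifold whose volume tends to zero, while the curvature stays bounded and the Ricci curvature stays uniformly positive. We put this manifold into the cross section as an extra factor, and it absorbs the loss of volume.

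\begin{remark}
Several of the tools are classical. Shrinking the fibers of a connection metric to obtain positive Ricci curvature is the method of \cite{Na}. Lemma \ref{lmneck} is a version, with curvature bounds, of the slowly varying cone construction of Colding and Naber \cite{CN}. Collapsing sequences of torus quotients of products of spheres appear in Wang-Ziller \cite{WZ} and Totaro \cite{To}. The metric in lemma \ref{lmbase} is modeled on the multi-center metrics of Majumdar-Papapetrou type. We include the proofs of all the lemmas.
\end{remark}

\section{\bf{Preliminary results}}
Here we fix notation and record the curvature formulas that will be used. They can be found in chapter $9$ of \cite{Be}, or follow from the Gauss, Codazzi and Riccati equations.

We write $g_S$ for the unit round metric on $S^3$, and $g_0$ for the product of unit round metrics on any power of $S^3$. For orthonormal $v,e$, the sectional curvature is $R(v,e,e,v)$. Paths of metrics are smooth. Before concatenating paths, we reparametrize them to be stationary near their endpoints. The cone over $(\Sigma,h)$ is the metric $d\varrho^2+\varrho^2h$, and $\varrho$ is called the radius.

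Let $f>0$ be a function on $(W,g_W)$, and let $(F,g_F)$ have dimension $d$. For the warped product $g_W+\epsilon^2f^2g_F$, the mixed Ricci curvatures vanish and
\begin{equation}\label{eqwarp}
\Ric|_{TW}=\Ric_W-d\,\frac{\nabla^2f}{f},\qquad
\Ric|_{TF}=\Ric_F-\epsilon^2\big(f\Delta f+(d-1)|\nabla f|^2\big)g_F.
\end{equation}
If $W$ is compact and $g_W,f,\epsilon,d$ are fixed, the full curvature is bounded in terms of a bound for $|\Rm(g_F)|$.

Next let $g=dr^2+\gamma_r$, with shape operator $S=\frac12\gamma_r^{-1}\partial_r\gamma_r$. Then
\begin{equation}\label{eqhyp}
\begin{aligned}
\Ric(\partial_r,\partial_r)&=-\tr(\partial_rS)-\tr(S^2),\\
\Ric(\partial_r,\cdot)&=\operatorname{div}S-d\tr S,\\
\Ric^{\top}&=\Ric(\gamma_r)-\partial_rS-(\tr S)S.
\end{aligned}
\end{equation}
The second line is evaluated on vectors tangent to a level set, and the third is an identity of endomorphisms of its tangent bundle. Moreover, with a dimensional constant $C$,
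\begin{equation}\label{eqhyp2}
|\Rm(g)|\leq C\big(|\Rm(\gamma_r)|+|S|^2+|\nabla^{\gamma_r}S|+|\partial_rS|\big).
\end{equation}

We need two consequences of O'Neill's formulas. First, suppose a circle acts freely and isometrically on $Y$, with Killing field $\xi$. For orthonormal $v,e\perp\xi$, the corresponding sectional curvature of the quotient is
\begin{equation}\label{eqcircle}
R(v,e,e,v)+3\frac{\langle\nabla_v\xi,e\rangle^2}{|\xi|^2}.
\end{equation}

Second, consider a Riemannian submersion with compact total space and totally geodesic fibers. Multiply the metric on the fibers by $\epsilon^2\leq 1$, keeping the horizontal spaces. Write the curvature tensor of the new metric as $R=R^0+E$. Here $R^0$ is the sum of the curvature tensor of the base, on the horizontal space, and that of the rescaled fiber, on the vertical space. Then, for unit vectors $X,e$ with $X$ horizontal,
\begin{equation}\label{eqcan}
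|E|\leq C,\qquad |E(X,e,e,X)|\leq C\epsilon.
\end{equation}
All norms refer to the new metric. The constant $C$ is independent of $\epsilon$ and is uniform over compact families of submersions.

Indeed, let $\mathcal{A}$ be the O'Neill tensor. By the formulas for the canonical variation, the components of $E$ in an adapted orthonormal frame with zero, one and two vertical entries are $O(\epsilon^2)$, $O(\epsilon)$ and $O(1)$ respectively. The remaining components vanish. Finally, $E(X,U,U,X)=|\mathcal{A}_XU|^2=O(\epsilon^2)$ for a unit vertical vector $U$.

We shall also use the following theorem \cite{Mo}.
\begin{theorem}[Moser]\label{thmMoser}
Let $k_t$, $0\leq t\leq 1$, be a path of metrics with constant total volume on a closed connected manifold. There is an isotopy $\psi_t$, starting at the identity, such that the volume density of $\psi_t^*k_t$ is independent of $t$.
\end{theorem}

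\section{\bf{Proof of theorem \ref{thm1}}}

\emph{Proof of theorem \ref{thm1}:}
We begin with the cross sections. Let $T=\mathbb{R}^2/2\pi\mathbb{Z}^2$, with coordinates $(x,y)$. A weight is an integral linear combination of $x$ and $y$. For weights $a,b$, let $S^3_{a,b}$ be the unit sphere of $\mathbb{C}^2$ with the $T$-action
$$(z_1,z_2)\mapsto(e^{ia}z_1,e^{ib}z_2).$$
In terms of the unit quaternion $z=z_1+z_2\mathbf{j}$, this action is
\begin{equation}\label{eqquat}
z\mapsto e^{i(a+b)/2}\,z\,e^{i(a-b)/2}.
\end{equation}
Set
$$Z=S^3_{x,y}\times S^3_{x+y,y}\times S^3_{x,x}.$$
The action of $T$ on $Z$ is free. Indeed, an element with a fixed point has $e^{ix}=1$ by the third factor, and then $e^{iy}=1$ by the second.

We shall divide by circles, so we need slightly more than positive Ricci curvature. Consider the condition
\begin{equation}\label{eqstar}
\Ric(v,v)>R(v,e,e,v)\qquad\text{for all unit vectors }v,e\text{ at the same point}.
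\end{equation}
Taking $e=v$ shows that it implies $\Ric>0$.

\begin{lemma}\label{lmpath}
Let $Q=(S^3)^k$. Let $T$ act on $S^3\times Q$, isometrically on the first factor and through a homomorphism $\rho:T\to SO(4)^k$ on $Q$. Let $G:S^3\to SO(4)^k$ be a smooth map such that
\begin{equation}\label{eqG}
G(tz)\rho(t)=\rho'(t)G(z)
\end{equation}
for some homomorphism $\rho':T\to SO(4)^k$. Put $\Psi(z,q)=(\iota(z),G(z)q)$, where $\iota$ is an isometry of $S^3$. Then $g_0$ and $\Psi^*g_0$ are joined by a path of $T$-invariant metrics satisfying (\ref{eqstar}).
\end{lemma}
\begin{proof}
Let $\omega=G^{-1}dG$. Regard $Q$ as a submanifold of $\mathbb{R}^{4k}$ and define
$$g_{\epsilon,s}=g_S+\epsilon^2|dq+s\omega q|^2,\qquad 0<\epsilon\leq1,\quad 0\leq s\leq 1.$$
By (\ref{eqG}), $t^*\omega=\rho(t)\omega\rho(t)^{-1}$. Hence $g_{\epsilon,s}$ is $T$-invariant. The projection to $(S^3,g_S)$ is a Riemannian submersion. Its fibers are totally geodesic, since horizontal transport acts on them by isometries.

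Let $v=X+U$ be a unit vector, split into horizontal and vertical parts, and put
$$\nu=|X|^2+\epsilon^{-2}|U|^2\geq1.$$
The tensor $R^0$ is the curvature tensor of a product of round $3$-spheres. Therefore $\Ric^0(v,v)=2\nu$, and $R^0(v,e,e,v)\leq\nu$ for every unit vector $e$. Since $|U|\leq\epsilon\sqrt{\nu}$, (\ref{eqcan}) gives
$$|E(v,e,e,v)|\leq C(\epsilon+|U|)\leq 2C\epsilon\nu.$$
It follows that
$$\Ric(v,v)-R(v,e,e,v)\geq(1-C'\epsilon)\nu.$$
Thus, for some $\epsilon_0>0$, all the metrics $g_{\epsilon_0,s}$ satisfy (\ref{eqstar}).

The product metrics $g_{\epsilon,0}$ have $E=0$, so they satisfy (\ref{eqstar}) for every $\epsilon$. The same holds for $g_{\epsilon,1}=\Psi^*g_{\epsilon,0}$. The required path moves $(\epsilon,s)$ along the segments
$$(1,0)\to(\epsilon_0,0)\to(\epsilon_0,1)\to(1,1).$$
\end{proof}

Let $A$ be the automorphism of $T$ given by $A(x,y)=(x-2y,y)$.

\begin{lemma}\label{lmshear}
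There is a diffeomorphism $\Phi$ of $Z$ with $\Phi(tz)=A(t)\Phi(z)$ for all $t\in T$, such that $g_0$ and $\Phi^*g_0$ are joined by a path of $T$-invariant metrics satisfying (\ref{eqstar}).
\end{lemma}
\begin{proof}
Let $S^3_{a,b}$ be one of the first two factors of $Z$. Then $a,b$ form a basis of the weight lattice. Let $\tau$ be the involution of this lattice with $\tau a=-a$ and $\tau b=b$.

For $\zeta\in\mathbb{C}$, put $\zeta^{[k]}=\zeta^k$ if $k>0$, $\zeta^{[0]}=1$, and $\zeta^{[k]}=\overline{\zeta}^{\,|k|}$ if $k<0$. For a weight $c=ka+lb$, define
$$U_c:S^3_{a,b}\to S^3,\qquad U_c(z)=\frac{z_1^{[k]}+z_2^{[l]}\mathbf{j}}{|z_1^{[k]}+z_2^{[l]}\mathbf{j}|}.$$
The denominator never vanishes, so $U_c$ is smooth. Since $ka-lb=-\tau c$, formula (\ref{eqquat}) gives
\begin{equation}\label{eqU}
U_c(tz)=e^{ic/2}\,U_c(z)\,e^{-i\tau c/2}.
\end{equation}

For each of the other two factors $S^3_{c,c'}$ of $Z$, define $G(z)\in SO(4)$ by
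$$G(z)q=U_{c+c'}(z)^{-1}\,q\,U_{c'-c}(z).$$
By (\ref{eqU}),
$$G(tz)\big(e^{i(c+c')/2}\,q\,e^{i(c-c')/2}\big)=e^{i\tau(c+c')/2}\,\big(G(z)q\big)\,e^{i\tau(c-c')/2}.$$
This is (\ref{eqG}), where $\rho'$ has weights $\tau c,\tau c'$. On $S^3_{a,b}$ itself take $\iota(z_1,z_2)=(\overline{z}_1,z_2)$, which changes the weights $a,b$ to $\tau a,\tau b$.

We obtain a diffeomorphism $\Psi$ of $Z$ of the form considered in lemma \ref{lmpath}. It satisfies $\Psi(tz)=A_\tau(t)\Psi(z)$, where the automorphism $A_\tau$ is determined by $c\circ A_\tau=\tau c$ for all weights $c$.

Call $\Psi_1$ and $\Psi_2$ the diffeomorphisms coming from the first and the second factor. The corresponding automorphisms are
$$A_1(x,y)=(-x,y),\qquad A_2(x,y)=(-x-2y,y).$$
Since $A_2A_1=A$, we set $\Phi=\Psi_2\circ\Psi_1$. By lemma \ref{lmpath}, there are paths from $g_0$ to $\Psi_1^*g_0$ and from $g_0$ to $\Psi_2^*g_0$. Follow the first by the pullback of the second under $\Psi_1$.
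\end{proof}

Denote the path in lemma \ref{lmshear} by $g_s$, $0\leq s\leq1$, and take it stationary near the endpoints. Extend it to all $s\geq0$ by
\begin{equation}\label{eqgs}
g_{k+s}=(\Phi^k)^*g_s,\qquad k\in\mathbb{N}.
\end{equation}
All these metrics are $T$-invariant, and each is isometric to a member of the compact family $\{g_s\}_{0\leq s\leq1}$.

\begin{lemma}\label{lmcollapse}
There are a closed simply connected $8$-manifold $N$, a path of metrics $\gamma_s$ on $N$ defined for $s\geq0$, and constants $c,C>0$ such that
$$\Ric(\gamma_s)\geq c\gamma_s,\qquad |\Rm(\gamma_s)|\leq C,\qquad \frac{c}{1+s}\leq\Vol(N,\gamma_s)\leq\frac{C}{1+s}.$$
\end{lemma}
\begin{proof}
Let $K\subset T$ be the circle $\{x=0\}$ and let $N=Z/K$. It is simply connected, because $Z$ is simply connected and $K$ is connected. Let $\gamma_s$ be the quotient of $g_s$.

For $0\leq s\leq1$, the map $\Phi^k$ induces an isometry from $(N,\gamma_{k+s})$ to $(Z,g_s)/A^k(K)$. The circle $A^k(K)$ is generated, with period $2\pi$, by the vector $(-2k,1)$.

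For $u\in\mathbb{R}^2$, let $\xi_u$ be the corresponding vector field on $Z$. The whole torus acts freely, so compactness gives
$$c|u|\leq|\xi_u|\leq C|u|,\qquad|\nabla\xi_u|\leq C|u|$$
for all $u$ and all $g_s$ with $0\leq s\leq1$. By (\ref{eqcircle}), the curvature of the quotient is bounded independently of $k$ and $s$.

Put $\xi=\xi_{(-2k,1)}$ and $e=\xi/|\xi|$. Summing (\ref{eqcircle}) over an orthonormal basis shows that the Ricci curvature of the quotient, in the direction of a unit vector $v\perp\xi$, is at least
$$\Ric(v,v)-R(v,e,e,v).$$
By (\ref{eqstar}) and compactness, this has a uniform positive lower bound. Finally, the volume of the quotient is $\int_Z(2\pi|\xi|)^{-1}$, which is comparable to $(1+k)^{-1}$.
\end{proof}

We shall build $M$ out of compact pieces with conical ends. The next definition is invariant under scaling.

\begin{definition}
A $\Lambda$-transition from $(\Sigma_-,h_-)$ to $(\Sigma_+,h_+)$ is a compact connected Riemannian manifold with $\Ric\geq0$ and boundary $\Sigma_-\sqcup\Sigma_+$, together with radii $0<2\varrho_-\leq\varrho_+$, such that the following hold.
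\begin{enumerate}
\item A collar of $\Sigma_-$ is isometric to a region $\varrho_-\leq\varrho<\varrho'$ in the cone over $(\Sigma_-,h_-)$. A collar of $\Sigma_+$ is isometric to a region $\varrho''<\varrho\leq\varrho_+$ in the cone over $(\Sigma_+,h_+)$.
\item If $d_-$ is the distance from $\Sigma_-$, then
$$|\Rm|\leq\frac{\Lambda}{(\varrho_-+d_-)^2},\qquad d_-\leq\Lambda\varrho_+,\qquad d_-|_{\Sigma_+}\geq\varrho_-.$$
\end{enumerate}
\end{definition}

\begin{lemma}\label{lmneck}
Let $k_t$, $0\leq t\leq1$, be a path of metrics of constant total volume on a closed connected manifold $\Sigma^m$. Assume $\Ric(k_t)\geq mk_t$ and $|\Rm(k_t)|\leq\Lambda_0$. Then there is a $\Lambda$-transition from $(\Sigma,k_0)$ to $(\Sigma,\frac14k_1)$, diffeomorphic to $[0,1]\times\Sigma$, where $\Lambda$ depends only on $m$ and $\Lambda_0$. The ratio $\varrho_+/\varrho_-$ can be taken arbitrarily large, and the volume is at least $c(m)\Vol(\Sigma,k_0)\varrho_+^{m+1}$.
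\end{lemma}
\begin{proof}
By theorem \ref{thmMoser}, we may assume that the volume density of $k_t$ is constant. Reparametrize and extend the path so that it is stationary for $t\leq\frac14$ and for $t\geq\frac34$.

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,0]$, $\chi=\frac12$ on $[1,\infty)$, and $\chi'<0$ on $(0,1)$. For small $\delta>0$ put $L=e^{1/\delta}$ and
$$\varphi(r)=\int_0^r\chi(\delta\log u)\,du,\qquad g=dr^2+\varphi(r)^2k_{\delta\log r},\qquad \tfrac12\leq r\leq2L.$$
Then
$$\frac r2\leq\varphi\leq r,\qquad \frac12\leq\varphi'\leq1,\qquad\varphi''=\frac{\delta\,\chi'(\delta\log r)}{r}\leq0.$$

The shape operator is $S=(\varphi'/\varphi)I+H$, where $H=\frac12k^{-1}\partial_rk$. Since the volume density is constant, $\tr H=0$. Also
\begin{equation}\label{eqH}
r|H|+r^2|\partial_rH|+r^2|\nabla H|\leq C_*\delta.
\end{equation}
Here and below, $C_*$ may depend on the path but not on $\delta$. By (\ref{eqhyp}), for a unit vector $v$ tangent to $\Sigma$,
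\begin{equation}\label{eqneck}
\begin{aligned}
\Ric(\partial_r,\partial_r)&=-m\frac{\varphi''}{\varphi}-\tr(H^2),\\
|\Ric(\partial_r,v)|&=|(\operatorname{div}H)(v)|\leq\frac{C_*\delta}{r^2},\\
\Ric(v,v)&\geq\frac{m-(m-1)\varphi'^2}{\varphi^2}-\frac{C_*\delta}{r^2}\geq\frac{1-C_*\delta}{r^2}.
\end{aligned}
\end{equation}

Where the path is stationary, $H$ vanishes identically and $\Ric\geq0$. In the remaining region we have $\frac14\leq\delta\log r\leq\frac34$, and hence
$$r^2\Ric(\partial_r,\partial_r)\geq c\delta-C_*\delta^2$$
with $c>0$. For small $\delta$, the product of the two diagonal terms in (\ref{eqneck}) therefore exceeds the square of the mixed term. So $\Ric>0$ there.

Take $\delta$ so small that also $C_*\delta\leq1$. Then (\ref{eqhyp2}) and (\ref{eqH}) give
$$|\Rm|\leq\frac{C(m)(1+\Lambda_0)}{r^2}.$$
For $r\leq1$, the metric is the cone over $k_0$ with radius $r$. For $r\geq L$, it is the cone over $\frac14k_1$ with radius $2\varphi$. Thus $\varrho_-=\frac12$, $2L\leq\varrho_+\leq4L$ and $\varrho_-+d_-=r$. This verifies the definition. The volume estimate follows by integrating over $L\leq r\leq2L$.
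\end{proof}

\begin{remark}
It is essential that $\Lambda$ does not depend on the length of the path. Our paths will become longer at each stage.
\end{remark}

The pieces which enlarge the fundamental group will be quotients of warped products with a $17$-dimensional fiber. We now construct their base, together with the base of an initial cap.

\begin{lemma}\label{lmbase}
There are a closed ball $W_0\subset\mathbb{C}^2$ centered at the origin, and a domain $W$ obtained from such a ball by removing two disjoint open balls interchanged by $w\mapsto-w$, with the following properties. Each of $W_0,W$ carries a metric and a positive function $f$, invariant under $w\mapsto -w$, such that
\begin{equation}\label{eqBE}
\Ric-17\frac{\nabla^2f}{f}\geq0.
\end{equation}
Moreover, there are constants $0<\alpha\leq\frac18$ and $0<\beta\leq\beta_0$ such that, in polar coordinates with a suitable radius $\varrho$:
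\begin{enumerate}
\item near the outer boundaries of $W_0$ and $W$, the metric is $d\varrho^2+\alpha^2\varrho^2g_S$ and $f=\beta\varrho$;
\item near each inner boundary of $W$, the metric is $d\varrho^2+\frac1{64}\varrho^2g_S$ and $f=\beta_0\varrho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g_E$ be the Euclidean metric. For a positive function $V$ on an open subset of $\mathbb{C}^2$, put
\begin{equation}\label{eqansatz}
g_W=V^{17/19}g_E,\qquad f=V^{-1/19}.
\end{equation}
Write $g_W=e^{2\phi}g_E$ and $f=e^\psi$, so that $2\phi+17\psi=0$. With Euclidean derivatives on the right, the conformal change formulas read
\begin{align*}
\Ric_W&=-2\nabla^2\phi+2\,d\phi\otimes d\phi-(\Delta\phi+2|\nabla\phi|^2)g_E,\\
\frac{\nabla_W^2f}{f}&=\nabla^2\psi+d\psi\otimes d\psi-d\phi\otimes d\psi-d\psi\otimes d\phi+\langle\nabla\phi,\nabla\psi\rangle g_E.
\end{align*}
The Hessians cancel in (\ref{eqBE}), and we find
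$$\Ric_W-17\frac{\nabla_W^2f}{f}=\frac{17}{38}\left(-\frac{\Delta V}{V}g_E+\frac{|\nabla V|^2g_E-dV\otimes dV}{V^2}\right).$$
Thus (\ref{eqBE}) holds whenever $V$ is superharmonic.

Let $\kappa=\frac{133}{68}$, and fix a unit vector $w_0\in\mathbb{C}^2$. Since $0<\kappa<2$, we have
$$\Delta|w|^{-\kappa}=-\kappa(2-\kappa)|w|^{-\kappa-2}<0.$$
For $W$ and $W_0$ respectively, start with the strictly superharmonic functions
$$|w-w_0|^{-\kappa}+|w+w_0|^{-\kappa},\qquad 2(1+|w|^2)^{-\kappa/2}.$$

We make them exactly radial on each end. Let $\ell>0$ be small. In the first function, cut off the smooth summand near each pole, over the annulus $\ell\leq|w\mp w_0|\leq2\ell$. The error in the Laplacian is $O(\ell^{-2})$, while the singular summand contributes at most $-c\ell^{-\kappa-2}$. For both functions, cut off the difference from $2|w|^{-\kappa}$ over $\ell^{-1}\leq|w|\leq2\ell^{-1}$. There the error is $O(\ell^{\kappa+3})$, while the main term is at most $-c\ell^{\kappa+2}$.

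For small $\ell$ we obtain positive, even, superharmonic functions $V$. Both equal $2|w|^{-\kappa}$ near infinity, and the first equals $|w\mp w_0|^{-\kappa}$ near $\pm w_0$.

Our choice of $\kappa$ gives $17\kappa/38=7/8$. So on each end, (\ref{eqansatz}) becomes
\begin{equation}\label{eqend}
g_W=dr^2+a(r)^2g_S,\qquad a(r)=\frac r8,\qquad f(r)=f_0r^{14/17}.
\end{equation}
Here $f_0>0$ is a constant, and $r$ is a constant multiple of $|w|^{1/8}$ or $|w\mp w_0|^{1/8}$.

For general $a$ and $f$, the radial and spherical eigenvalues of the tensor in (\ref{eqBE}) are
$$-3\frac{a''}{a}-17\frac{f''}{f},\qquad -\frac{a''}{a}+\frac{2(1-a'^2)}{a^2}-17\frac{a'f'}{af}.$$
Suppose $a,f$ are increasing and concave on $(0,\infty)$, tend to zero at $0$, and $a'\leq\frac18$. Then $rf'\leq f$, so $af'/f\leq\frac18$. The first eigenvalue is nonnegative, and the second is at least $(2-\frac{19}{64})a^{-2}$. We may therefore modify the functions in (\ref{eqend}) in any way which retains these properties.

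On the two inner ends, replace $f$ by a concave smoothing of $\min(f,\beta_0r)$. Take $\beta_0$ so large that the change occurs within the region where (\ref{eqend}) holds. This gives (2), with $\varrho=r$.

On the outer end, which is the same for $W$ and $W_0$, fix a large $r_*$. For $r\geq r_*$ replace $a$ and $f$ by
$$\alpha(r+r_1)\quad\text{and}\quad\beta(r+r_1),\qquad\text{where}\quad\alpha=\frac{a(r_*)}{r_*+r_1},\quad\beta=\frac{f(r_*)}{r_*+r_1}.$$
If $r_1$ is large, then $\alpha\leq\frac18$, $\beta\leq\beta_0$, and both derivatives jump down at $r_*$. Smooth the corners concavely. This gives (1), with $\varrho=r+r_1$. Finally, truncate every end within its conical part.
\end{proof}

We truncate the outer end of $W$ so far out that its radius is at least twice the inner radius, and its distance from the inner boundary is at least the inner radius. From now on $W,W_0,f,\alpha,\beta,\beta_0$ are fixed. Put
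\begin{equation}\label{eqtheta}
\theta=\frac{\alpha^3\beta^{17}}{(\frac14)^3(2\beta_0)^{17}}<1,\qquad \mathsf{v}(s)=\Vol(N,\gamma_s).
\end{equation}
Let $s_1=0$, and let $s_{j+1}$ be the first $s>s_j$ with $\mathsf{v}(s)=\theta\,\mathsf{v}(s_j)$. It exists by lemma \ref{lmcollapse}. The same lemma gives
\begin{equation}\label{eqv}
\theta\,\mathsf{v}(s_j)\leq \mathsf{v}(s)\leq C\mathsf{v}(s_j)\qquad\text{for }s_j\leq s\leq s_{j+1},
\end{equation}
with $C$ independent of $j$. Let $\mathsf{g}_j=g_0+\gamma_{s_j}$ be the product metric on the $17$-manifold $Z\times N$. These metrics have uniformly bounded curvature and uniformly positive Ricci curvature.

For $j\geq1$, define cyclic subgroups of $T$ by
$$\Gamma_j=\Big\langle\Big(0,\frac{2\pi}{2^j}\Big)\Big\rangle,\qquad D_j=\Big\langle\Big(\pi,\frac{2\pi}{2^{j+1}}\Big)\Big\rangle.$$
They have orders $2^j$ and $2^{j+1}$, and $\Gamma_j$ is the kernel of $e^{ix}:D_j\to\{\pm1\}$. Since $A^k(x,y)=(x-2ky,y)$,
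\begin{equation}\label{eqAD}
A^{2^{j-1}}(D_j)=\Gamma_{j+1}.
\end{equation}

Let $D_j$ act on $W$ and $W_0$ through multiplication by $e^{ix}=\pm1$. Its diagonal actions on $W\times Z$ and $W_0\times Z$ are free, because it acts freely on $Z$. Set
$$B_1=\big((W_0\times Z)/D_1\big)\times N,\qquad B_j=\big((W\times Z)/D_j\big)\times N\quad(j\geq2).$$
Give $B_j$ the metric induced by $g_W+\epsilon^2f^2\mathsf{g}_j$, where $g_W$ and $f$ come from lemma \ref{lmbase}. The number $\epsilon>0$ will be fixed below, independently of $j$. By (\ref{eqwarp}) and (\ref{eqBE}), every $B_j$ has $\Ric\geq0$ once $\epsilon$ is small.

The outer end of $B_j$ is conical, with cross section
$$\Sigma_j^+=\big((S^3_{x,x}\times Z)/D_j\big)\times N,\qquad h_j^+=\alpha^2g_S+\epsilon^2\beta^2\mathsf{g}_j.$$
For $j\geq2$, the group $D_j$ interchanges the two inner spheres of $W$, and $\Gamma_j$ fixes each of them pointwise. So $B_j$ has a single inner end, with cross section
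$$\Sigma_j^-=\big((S^3_{0,0}\times Z)/\Gamma_j\big)\times N,\qquad h_j^-=\tfrac1{64}g_S+\epsilon^2\beta_0^2\mathsf{g}_j.$$

For fixed $\epsilon$, the curvature of $B_j$ is bounded independently of $j$. The distance from its inner boundary is the corresponding distance in $W$, and its two radii do not depend on $j$. Hence, for $j\geq2$, $B_j$ is a $\Lambda$-transition from $(\Sigma_j^-,h_j^-)$ to $(\Sigma_j^+,h_j^+)$, with $\Lambda$ independent of $j$.

\begin{claim}\label{cl1}
If $\epsilon$ is sufficiently small, then for every $j\geq1$ there is a $\Lambda$-transition $P_j$ from $(\Sigma_j^+,h_j^+)$ to $(\Sigma_{j+1}^-,h_{j+1}^-)$, diffeomorphic to $[0,1]\times\Sigma_j^+$. Both $\epsilon$ and $\Lambda$ are independent of $j$.
\end{claim}
\begin{proof}
For $z\in Z$, let $u(z)\in S^3_{x,x}$ be its third component. On $S^3_{x,x}$, the torus acts by left multiplication by $e^{ix}$. Hence
$$\Psi_0:S^3_{x,x}\times Z\to S^3_{0,0}\times Z,\qquad\Psi_0(q,z)=(u(z)^{-1}q,z)$$
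is a $T$-equivariant diffeomorphism. It has the form considered in lemma \ref{lmpath}, with the third factor of $Z$ as the base. Put
$$\Xi_j=(\mathrm{id}\times\Phi^{2^{j-1}})\circ\Psi_0.$$
By (\ref{eqAD}), $\Xi_j\times\mathrm{id}_N$ descends to a diffeomorphism $\Sigma_j^+\to\Sigma_{j+1}^-$. We use it to identify these manifolds.

On $S^3_{x,x}\times Z$, first join $g_0$ to $\Psi_0^*g_0$ by lemma \ref{lmpath}. Then continue along $\Psi_0^*(g_S+g_s)$ for $0\leq s\leq2^{j-1}$. By (\ref{eqgs}), this path ends at $\Xi_j^*g_0$. It consists of $T$-invariant metrics of positive Ricci curvature. Each is isometric to a member of one compact family of such metrics, independent of $j$.

Divide this path by $D_j$ and take the product with $\gamma_{s_j}$. After that, keep the first factor fixed and let $\gamma_s$ run from $s=s_j$ to $s=s_{j+1}$. We obtain a path $\widehat h_t$, $0\leq t\leq1$, from the metric $g_S+\mathsf{g}_j$ on $\Sigma_j^+$ to the metric $g_S+\mathsf{g}_{j+1}$ on $\Sigma_{j+1}^-$. By lemma \ref{lmcollapse} and (\ref{eqv}),
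\begin{equation}\label{eqhat}
\Ric(\widehat h_t)\geq c\,\widehat h_t,\qquad|\Rm(\widehat h_t)|\leq C,\qquad c\leq\frac{\Vol(\widehat h_t)}{\Vol(\widehat h_0)}\leq C.
\end{equation}
In this proof, $c$ and $C$ are positive constants independent of $j$, $t$ and $\epsilon$.

Choose $\sigma_t>0$ so that $\sigma_t^2\widehat h_t$ has the same volume as $h_j^+$. Explicitly,
$$\sigma_t^{20}=\alpha^3(\epsilon\beta)^{17}\,\frac{\Vol(\widehat h_0)}{\Vol(\widehat h_t)}.$$
Thus
\begin{equation}\label{eqsigma}
c\,\epsilon^{17/20}\leq\sigma_t\leq C\epsilon^{17/20}.
\end{equation}
The metric $4h_{j+1}^-$ has this same volume. Indeed, $|D_j|=|\Gamma_{j+1}|$, and by (\ref{eqtheta}),
$$(\tfrac14)^3(2\epsilon\beta_0)^{17}\mathsf{v}(s_{j+1})=\alpha^3(\epsilon\beta)^{17}\mathsf{v}(s_j).$$

Now form a path $k_t$ from $h_j^+$ to $4h_{j+1}^-$ in three stages.
\begin{enumerate}
\item Use the metrics $a^2g_S+b^2\mathsf{g}_j$ on $\Sigma_j^+$, with $(a,b)$ moving from $(\alpha,\epsilon\beta)$ to $(\sigma_0,\sigma_0)$.
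\item Follow $\sigma_t^2\widehat h_t$.
\item Use the metrics $a^2g_S+b^2\mathsf{g}_{j+1}$ on $\Sigma_{j+1}^-$, with $(a,b)$ moving from $(\sigma_1,\sigma_1)$ to $(\frac14,2\epsilon\beta_0)$.
\end{enumerate}
In the first and third stages, let $(\log a,\log b)$ move along a line segment. The logarithm of the volume is affine along the segment and has equal values at its endpoints. So the volume is constant along the whole path.

For small $\epsilon$, we have $a\leq\frac14$ and $b\leq C\epsilon^{17/20}$ in the first and third stages. The round $3$-sphere of radius $a$ then has Ricci curvature at least $32$. Together with (\ref{eqhat}) and (\ref{eqsigma}), this shows that $\Ric(k_t)\geq20k_t$ for all $t$ and $j$, provided $\epsilon$ is small enough.

Fix such an $\epsilon$, small enough also that all $B_j$ have $\Ric\geq0$. Then $a$, $b$ and $\sigma_t$ have a positive lower bound independent of $j$. Hence $|\Rm(k_t)|\leq\Lambda_0$, with $\Lambda_0$ independent of $j$. Apply lemma \ref{lmneck} with $m=20$.
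\end{proof}

Rescale the pieces successively so that the radii agree along each common cross section, and glue them:
$$M=B_1\cup P_1\cup B_2\cup P_2\cup\cdots.$$
Near each seam the metric is an annulus in a cone. So $M$ is a smooth connected $21$-manifold without boundary, and $\Ric\geq0$.

Let $\varrho_0,\varrho_1,\dots$ be the radii at the successive seams. Then $\varrho_i\geq2\varrho_{i-1}$. A curve crossing the $i$-th transition has length at least $\varrho_{i-1}$, so $M$ is complete.

Fix $p\in B_1$, and let $q$ lie in the $i$-th transition. Going back through the preceding transitions one at a time, we get
\begin{equation}\label{eqdist}
d(p,q)\leq\operatorname{diam}B_1+\Lambda(\varrho_1+\cdots+\varrho_{i-1})+d_-(q)\leq C\big(\varrho_{i-1}+d_-(q)\big).
\end{equation}
On the other hand, $|\Rm|(q)\leq\Lambda(\varrho_{i-1}+d_-(q))^{-2}$. Since $B_1$ is compact, $M$ has quadratic curvature decay.

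\begin{claim}\label{cl2}
$\pi_1(M)\cong\mathbb{Z}[\frac12]/\mathbb{Z}$.
\end{claim}
\begin{proof}
The spaces $W$, $W_0$, $Z$, $N$ and $S^3$ are simply connected. Hence $\pi_1(B_j)=D_j$, and $\pi_1(\Sigma_j^+)\to\pi_1(B_j)$ is an isomorphism. For $j\geq2$, the map $\pi_1(\Sigma_j^-)\to\pi_1(B_j)$ is the inclusion $\Gamma_j\subset D_j$.

Let $M_j=B_1\cup P_1\cup\cdots\cup B_j\cup P_j$. We show by induction that $\pi_1(\partial M_j)\to\pi_1(M_j)$ is an isomorphism and that $\pi_1(M_j)\cong D_j$. This holds for $j=1$, because $P_1$ is a product. If it holds for $j-1$, van Kampen's theorem gives
$$\pi_1(M_j)=\pi_1(M_{j-1})*_{\Gamma_j}D_j=D_j.$$
The assertion about $\partial M_j$ follows since $P_j$ is a product. The same formula shows that $\pi_1(M_{j-1})\to\pi_1(M_j)$ is injective, with image of index two.

Therefore $\pi_1(M)$ is an increasing union of cyclic groups of orders $4,8,16,\dots$. This union is $\mathbb{Z}[\frac12]/\mathbb{Z}$.
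\end{proof}

This proves theorem \ref{thm1}.

\section{\bf{Proof of the corollaries}}

\emph{Proof of corollary \ref{cor1}:}
Taking the product with a flat torus preserves nonnegative Ricci curvature and quadratic curvature decay. This gives the first assertion.

For the second, let $\mathbb{Z}[\frac12]$ act on $\widetilde M\times\mathbb{R}$, through its quotient $\pi_1(M)$ on the first factor and by translations on the second. The quotient by the subgroup $\mathbb{Z}$ is $\widetilde M\times S^1$. On this space $\pi_1(M)$ acts freely and properly discontinuously, because it does so on $\widetilde M$. The full quotient is therefore a complete $22$-manifold with fundamental group $\mathbb{Z}[\frac12]$.

It is locally isometric to $M\times\mathbb{R}$, and its projection to $M$ is a Riemannian submersion with circle fibers of length one. So it has nonnegative Ricci curvature and quadratic curvature decay. Products with flat tori give the higher dimensions.

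\medskip

\emph{Proof of corollary \ref{cor2}:}
Let $L_j$ be the outer radius of $P_j$ in $M$. By lemma \ref{lmneck}, we may choose the $L_j$ successively, as large as we wish, without changing $\Lambda$ or the cross sections. By (\ref{eqdist}) and the volume estimate in lemma \ref{lmneck},
$$P_j\subset B(p,C_1L_j),\qquad\Vol(P_j)\geq c_jL_j^{21}.$$
Here $C_1$ is independent of $j$, and neither $C_1$ nor the numbers $c_j>0$ depend on the choice of the radii.

Choose $L_j$ so large that $\eta(r)\leq c_{j+1}C_1^{-21}$ for all $r\geq C_1L_j$. If $C_1L_j\leq r\leq C_1L_{j+1}$, the Bishop-Gromov inequality gives
$$\frac{\Vol(B(p,r))}{r^{21}}\geq\frac{\Vol(B(p,C_1L_{j+1}))}{(C_1L_{j+1})^{21}}\geq c_{j+1}C_1^{-21}\geq\eta(r).$$

\section{\bf{The collapsing factor revisited}}
We end with two comments on $N$, which are not used in the proofs. This factor contributes nothing to the fundamental group. Its purpose is to supply the equality of volumes in claim \ref{cl1}. If its metric were held fixed, the factor $\theta$ lost at each stage would have to come from shrinking the spheres, and $r^2|\Rm|$ would be unbounded.

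It also matters that lemma \ref{lmcollapse} gives a path on one manifold, since lemma \ref{lmneck} does not apply to a mere sequence. Petrunin, Rong and Tuschmann \cite{PRT} showed that a continuous family of metrics with uniformly pinched positive sectional curvature on a closed simply connected manifold cannot converge to a space of lower dimension. Lemma \ref{lmcollapse} requires positivity only of the Ricci curvature, and it makes no assertion of convergence. The metrics induced on $Z/T$ are periodic up to isometry, while the Euler class of the circle bundle $N\to Z/T$ is sheared at each period.

\end{document}
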